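# FREE $G$-SPECTRA, MATRIX FACTORIZATIONS, AND PRODUCTS OF SPHERES

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We prove that a minimal periodic complex or matrix factorization whose support is the closed point of an $r$-dimensional Noetherian local ring containing a field has rank at least $e^{\sqrt r}/(2\sqrt r)$. Using the algebraic model for rational cofree $G$-spectra and a modular substitute for it, we deduce a superpolynomial lower bound for the homology of finite free $G$-spectra. The bound holds for every compact Lie group and is uniform in the coefficient field. As a consequence, a finite group acting freely on a finite complex homotopy equivalent to a product of $m$ spheres has rank less than $(m+3)^2$, with no condition on the primes, the dimensions of the spheres, or the action on homology.

## Contents

1. Introduction

**Part 1. The rank bound**

2. Factorizations and reduction to positive characteristic
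3. The annihilator divisor
4. Test bundles
5. Proof of the rank bound

**Part 2. Free $G$-spectra**

6. The rational case
7. The modular case
8. Compact Lie groups and products of spheres

## 1. INTRODUCTION

In this paper we ask how little homology a finite free $G$-spectrum can have. A torus of rank $r$ acts freely on itself, with total Betti number $2^r$. The conjectures of Halperin [22] and Carlsson [13] predict that no finite complex with a free action of a torus, or of $(\mathbb Z/p)^r$, does better. We prove a superpolynomial bound which holds in the stable setting and over every field.

We first describe the results; the numbers in parentheses locate them in the text.

**Algebraic models and small spectra.** Let $G$ be a connected compact Lie group of rank $r$. Greenlees and Shipley [21] model rational free $G$-spectra by torsion dg-modules over the polynomial ring $H^*BG$. Pol and Williamson [31] model rational cofree $G$-spectra by complete dg-modules, compatibly with tensor products. In either model a finite free spectrum becomes a dg-module with finite dimensional homology, and the total Betti number of the spectrum is the rank of the minimal free model of that module.

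The stable question is therefore a question about ranks of differential modules, and its answer is not $2^r$. For $r\geq 8$, Iyengar and Walker [28] constructed dg-modules of smaller rank, and the algebraic model realizes these as spectra. No superlinear lower bound appears to have been published.

**The rank bound.** Our main algebraic result treats complexes and matrix factorizations together. A *factorization* is a finite free $\mathbb Z/2$-graded module with an odd endomorphism whose square is a scalar, possibly zero. For $r\geq1$ put
$$B(r)=\sqrt{2/r}\,\sinh\!\big(r\operatorname{arsinh}(r^{-1/2})\big).$$
Then $B(r)\geq e^{\sqrt r}/(2\sqrt r)$, and $B(r)$ is asymptotic to $e^{\sqrt r}/\sqrt{2r}$.

**Theorem** (5.3). *Let $(R,\mathfrak m)$ be a Noetherian local ring which contains a field and has dimension at least $r$. Every minimal factorization with support $\{\mathfrak m\}$ has rank at least $B(r)$. If $R$ does not contain a field, the same holds when $\dim R\geq r+1$.*

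There is no hypothesis of regularity, grading, flag, or multiplicative structure, and no condition on the Euler characteristic of the homology.

**Free $G$-spectra.** For a field $k$, write $\operatorname{rk}_kG$ for the rank of $G$ if $k$ has characteristic zero, and for the $p$-rank of $G$ if $k$ has characteristic $p$.

**Theorem** (8.1). *Let $G$ be a compact Lie group with $r=\operatorname{rk}_kG\geq1$, and let $X$ be a finite free $G$-spectrum with $H_*(X;k)\neq0$. Then*
$$\dim_kH_*(X;k)\ \geq\ \frac{e^{\sqrt r}}{4\sqrt r}.$$

The statement in Section 8 also allows isotropy. Applied to suspension spectra, it bounds the homology in Carlsson's conjecture by a superpolynomial function which does not depend on the prime.

**Products of spheres.** The rank conjecture asserts that a finite group acting freely on a product of $m$ spheres has rank at most $m$; see [6]. It is known for $m=2$ [24], for spheres of equal dimension in most cases [12, 1], and for primes large compared with the dimension [23]. For the $2$-rank it follows from [32]. For arbitrary dimensions and odd primes, the general bounds we know of, such as that of Browder [8], are exponential in $m$. We obtain a quadratic one.

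**Theorem** (8.3). *If a finite group acts freely on a finite complex homotopy equivalent to a product of $m$ spheres, then its rank is less than $(m+3)^2$.*

**The method.** We follow the identity endomorphism of a factorization $F$ on a blow-up $Y$ of $\operatorname{Spec}R$. On a suitable $Y$ its annihilator is a divisor $D$, which we approximate by an anti-ample divisor $Z$. The identity stays nonzero when multiplied by almost any section vanishing to order less than $Z$. On the other hand, it becomes a boundary once poles of order $rZ$ are allowed.

This gives an inequality between the cohomology of a vector bundle on the two sides of $Z$, and $F$ enters it only through its rank. We choose the bundle so that its Hilbert polynomial is a Chebyshev polynomial. Such a polynomial is small on $[-r,0]$ and has size about $e^{2\sqrt r}$ at $1$.

**Contribution of this paper and related work.** We do not prove the conjectures of Halperin and Carlsson or the rank conjecture, and our bound is not exponential. It is weaker than the sharp bounds where those are known. Walker [33] proved the bound $2^r$ for free resolutions over a large class of rings. VandeBogert [32] recently proved it for complexes in characteristic two, and with it Carlsson's conjecture at $p=2$.

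For dg-modules in characteristic zero, and uniformly in an odd prime, the published general bounds known to us are linear in $r$; see [5, 2, 3] and the account in [4]. They are better than ours for small $r$. For matrix factorizations, exponential growth was conjectured by Buchweitz, Greuel and Schreyer [10] and proved for generic forms by Erman [19].

Our contribution is a superpolynomial bound valid in all these settings at once. Several ingredients come from elsewhere.

- The test bundles are the supernatural bundles of Eisenbud and Schreyer [18], which Eisenbud and Erman [17] paired with free complexes. Zoller [34] applied Boij–Söderberg theory to the toral rank.
- Their asymptotic use in positive characteristic follows the lim Ulrich methods of Ma [30] and Iyengar, Ma and Walker [27].
- Lemma 5.1 is a form of the Briançon–Skoda argument [29].
- Diagonalization by blowing up appears in [25], and the approximation of $D$ is modelled on the nef envelopes of [7].
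- Section 7 uses Carlson's rank varieties [11].

**Outline of the paper.** Part 1 is algebraic. Section 2 reduces the problem to a normal ring of characteristic $p$, and Section 3 constructs the divisors $D$ and $Z$. Section 4 estimates the cohomology of the test bundles, and Section 5 proves the rank bound. Part 2 attaches periodic complexes to equivariant spectra, first for tori and then for elementary abelian groups, and draws the topological conclusions.

**Conventions.** Rings are commutative and Noetherian. We write $\ell$ for length, $e(I)$ for Hilbert–Samuel multiplicity, and $k(\mathfrak p)$ for a residue field. The homology of a $G$-spectrum means that of its underlying spectrum.

# Part 1. The rank bound

## 2. FACTORIZATIONS AND REDUCTION TO POSITIVE CHARACTERISTIC

**Definition 2.1.** A *factorization* over a ring $R$ is a finite free $\mathbb Z/2$-graded module $F$ with an odd endomorphism $d$ such that $d^2=w\cdot\mathrm{id}$ for some $w\in R$. If $w=0$ we call $F$ a *periodic complex*.

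- The module $\operatorname{End}(F)$ is a $\mathbb Z/2$-graded dg-algebra, with differential $\partial f=df-(-1)^{|f|}fd$.
- The *support* of $F$ is the closed subset of $\operatorname{Spec}R$ defined by the annihilator of $[\mathrm{id}]\in H(\operatorname{End}F)$.
- If $(R,\mathfrak m)$ is local, $F$ is *minimal* if $dF\subseteq\mathfrak mF$, and *isolated* if it is minimal with support $\{\mathfrak m\}$.

A nonzero minimal factorization has $\mathfrak m$ in its support, since every boundary in $\operatorname{End}(F)$ has entries in $\mathfrak m$. Hence $F$ is isolated exactly when it is nonzero and minimal and a power of $\mathfrak m$ kills $[\mathrm{id}]$.

This condition is preserved by base change along any local homomorphism $R\to R'$ for which $R'/\mathfrak mR'$ is Artinian. In characteristic $p$ it is preserved by Frobenius. For $q=p^e$ we write $F^{[q]}$ for the factorization obtained by raising the entries of $d$ to the $q$-th power.

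**Lemma 2.2.** *A periodic complex $F$ over a local ring $(R,\mathfrak m,k)$ is the direct sum of a contractible complex and a minimal complex of rank $\dim_kH(F\otimes k)$. In particular, over any ring, $\mathfrak p$ lies in the support of a periodic complex $F$ if and only if $H(F\otimes k(\mathfrak p))\neq0$.*

*Proof.* If $F$ is not minimal, choose a homogeneous element $u$ and a homogeneous linear form $\lambda$ with $\lambda(du)=1$. Then $x\mapsto\lambda(dx)u+\lambda(x)du$ is a retraction onto the contractible subcomplex with basis $u,du$. Split this off and repeat. $\square$

We use the following theorem of Hochster.

**Theorem 2.3** ([9, 8.4.1]). *Consider a finite system of polynomial equations over $\mathbb Z$ in unknowns $X_1,\dots,X_r,Y_1,\dots,Y_s$. Suppose it has a solution in a local ring containing a field, in which the $X_i$ form a system of parameters. Then it has such a solution in the localization at a maximal ideal of a finitely generated domain over a finite field.*

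**Proposition 2.4.** *Suppose there is an isolated factorization of rank $b$ over a local ring which contains a field and has dimension at least $r$. Then there is one over the local ring at a closed point of a normal variety of dimension $r$ over some $\overline{\mathbb F}_p$.*

*Proof.* After dividing by part of a system of parameters we may assume the dimension is $r$. Choose parameters $x_1,\dots,x_r$ which kill $[\mathrm{id}]$. There are odd matrices $h_i$, an integer $N$, and elements $y_{uvi}$ with
$$d^2=w\cdot\mathrm{id},\qquad dh_i+h_id=x_i\cdot\mathrm{id},\qquad (d_{uv})^N=\sum_i y_{uvi}\,x_i ,$$
where $d_{uv}$ runs over the entries of $d$. Conversely, any solution of these equations in which the $x_i$ form a system of parameters is an isolated factorization of rank $b$.

Apply Theorem 2.3. Then extend scalars to $\overline{\mathbb F}_p$, pass to the normalization of an irreducible component, and localize at a point above the given one. These steps preserve both the dimension and the property of being isolated. $\square$

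## 3. THE ANNIHILATOR DIVISOR

**Hypothesis 3.1.** From here to the end of Proposition 5.2, $(R,\mathfrak m)$ is the local ring at a closed point of a normal variety of dimension $r\geq2$ over $k=\overline{\mathbb F}_p$, and $n=r-1$. We fix an isolated factorization $F$ of rank $b$, and put $A=\operatorname{End}(F)$ and $A^{[q]}=\operatorname{End}(F^{[q]})$. The letter $q$ always denotes a power of $p$.

Since $A$ is acyclic at the generic point, its even and odd parts both have rank $b^2/2$.

By a *model* we mean the normalized blow-up $Y$ of an $\mathfrak m$-primary ideal. An *exceptional divisor* is a nonzero effective Cartier divisor $D$ on a model, supported on the closed fibre. Since $R$ is normal,
$$\mathfrak a(D)=H^0(Y,\mathcal O_Y(-D))$$
is an $\mathfrak m$-primary ideal of $R$. It does not change when $D$ is pulled back to a model dominating $Y$, and we use the same letter for the pullback.

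**Theorem 3.2** (Cutkosky [14, 6.5]). *Let $R$ be an analytically unramified local ring of dimension $r$, and let $\mathfrak a_j$ be $\mathfrak m$-primary ideals with $\mathfrak a_i\mathfrak a_j\subseteq\mathfrak a_{i+j}$. Then the following limits exist and are equal:*
$$\lim_{j\to\infty}\frac{r!\,\ell(R/\mathfrak a_j)}{j^r}=\lim_{j\to\infty}\frac{e(\mathfrak a_j)}{j^r}.$$

Our ring is excellent and normal, so the theorem applies. We write $\operatorname{vol}(D)$ for the limit attached to $\mathfrak a_j=\mathfrak a(jD)$. Volume is increasing in $D$, and $\operatorname{vol}(cD)=c^r\operatorname{vol}(D)$. If $I\mathcal O_Y=\mathcal O_Y(-Z)$ for an $\mathfrak m$-primary ideal $I$, then $\mathfrak a(jZ)$ is the integral closure of $I^j$, so $\operatorname{vol}(Z)=e(I)$.

**Proposition 3.3.** *There is a model $Y_0$ with an exceptional divisor $D$ of positive volume which has the following property. For every model $Y$ dominating $Y_0$ and every $q$, the annihilator of $[\mathrm{id}]$ in the homology sheaf of $A^{[q]}\otimes\mathcal O_Y$ is $\mathcal O_Y(-qD)$.*

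*Proof.* Put $\rho=b^2/2$, and let $I_j$ be the ideal of $j\times j$ minors of $\partial\colon A\to A$. For $\mathfrak p\neq\mathfrak m$ the complex $A\otimes k(\mathfrak p)$ is acyclic, so $\partial$ has rank $\rho$ there. The entries of $\partial$ lie in $\mathfrak m$. Thus $I_1,\dots,I_\rho$ are $\mathfrak m$-primary and $I_{\rho+1}=0$. Let $Y_0$ be the normalized blow-up of $\mathfrak b=I_1\cdots I_\rho$.

Over a local ring $\mathcal O$ of $Y_0$, every $I_j$ is principal. One entry $g_1$ of $\partial$ therefore divides all the others, and we can clear its row and column. If $M$ is the remaining block, then $I_j\mathcal O=g_1I_{j-1}(M)$, so the ideals of minors of $M$ are again principal. By induction $\partial$ has a Smith normal form. That is, there are bases $(u_i)$ and $(w_i)$ of $A\otimes\mathcal O$ with
$$\partial u_i=g_iw_i\ \ (i\leq\rho),\qquad \partial u_i=0\ \ (i>\rho),\qquad g_1\mid g_2\mid\dots\mid g_\rho\neq0 .$$
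Here we ignore the $\mathbb Z/2$-grading.

Since $\partial^2=0$ and $\mathcal O$ is a domain, $w_1,\dots,w_\rho$ span a direct summand of rank $\rho$ contained in $\ker\partial$. They therefore span $\ker\partial$, and $u_1,\dots,u_\rho,w_1,\dots,w_\rho$ is a basis of $A\otimes\mathcal O$. So $A\otimes\mathcal O$ is the direct sum of the complexes $\mathcal O\xrightarrow{g_i}\mathcal O$.

The product $g_1\cdots g_j$ generates $I_j\mathcal O$. Hence the elements $g_\rho$ are local equations for an effective Cartier divisor $D$ supported on the closed fibre. It dominates the divisor of $I_1$, so $\operatorname{vol}(D)\geq e(I_1)>0$.

The direct sum decomposition survives pullback to $Y$ and base change along Frobenius. The homology sheaf of $A^{[q]}\otimes\mathcal O_Y$ is thus locally $\bigoplus_i\mathcal O_Y/(g_i^q)$, which has annihilator $(g_\rho^q)$. This homology sheaf is a sheaf of rings with unit $[\mathrm{id}]$, so $[\mathrm{id}]$ has the same annihilator. $\square$

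The divisor $-D$ need not be nef. We can replace it by an ample one at a small cost in volume.

**Proposition 3.4.** *Let $0<\epsilon<1$. There are a power $c$ of $p$, a model $Y$ dominating $Y_0$, an exceptional divisor $Z$ on $Y$, and a finite $R$-morphism $\phi\colon Y\to\mathbb P^n_R$ such that*
$$Z\geq cD,\qquad \operatorname{vol}(cD)\geq(1-\epsilon)\operatorname{vol}(Z),\qquad \phi^*\mathcal O(1)=\mathcal O_Y(-Z).$$

*Proof.* By Theorem 3.2 there is a power $j$ of $p$ such that $\mathfrak c=\mathfrak a(jD)$ satisfies $(1-\epsilon)e(\mathfrak c)<j^r\operatorname{vol}(D)$. Choose $s$ with $\mathfrak c^s\subseteq\mathfrak b$. For a sufficiently large power $N$ of $p$, the ideal $I=\mathfrak c^N\mathfrak b$ satisfies
$$(1-\epsilon)\,e(I)\leq(1-\epsilon)(N+s)^re(\mathfrak c)\leq(jN)^r\operatorname{vol}(D).$$

Let $Y$ be the normalized blow-up of $I$, write $I\mathcal O_Y=\mathcal O_Y(-Z)$, and put $c=jN$. The ideal $\mathfrak b\mathcal O_Y$ is invertible, so $Y$ dominates $Y_0$. We have $Z\geq cD$ because $\mathfrak c\mathcal O_Y\subseteq\mathcal O_Y(-jD)$, and $\operatorname{vol}(Z)=e(I)$.

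As $k$ is infinite, $I$ has a reduction with $r$ generators. These generate $\mathcal O_Y(-Z)$ and define the finite morphism $\phi$. $\square$

## 4. TEST BUNDLES

**Notation 4.1.** Fix $\epsilon$ and the data of Proposition 3.4. Replace $F$ by $F^{[c]}$ and $D$ by $cD$. This changes neither $b$ nor the conclusion of Proposition 3.3. Writing $v=\operatorname{vol}(Z)$, we now have
$$D\leq Z,\qquad \operatorname{vol}(D)\geq(1-\epsilon)v .$$

Let $P=(\mathbb P^1_k)^n$, and let $\pi\colon P\to\mathbb P^n_k$ be given by multiplication of binary linear forms. This map is finite and flat of degree $n!$, and $\pi^*\mathcal O(1)=\mathcal O(\mathbf 1)$, where $\mathbf 1=(1,\dots,1)$. We use the same letter for its base change to $R$. For $a\in\mathbb Z^n$ define
$$\mathcal E_a=\phi^*\pi_*\mathcal O(a).$$
This is a vector bundle of rank $n!$ on $Y$, and $\mathcal E_a(-Z)=\mathcal E_{a+\mathbf 1}$. Put $|a|=\max_l|a_l|$.

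**Lemma 4.2.** *There are constants $a_0$ and $C$, independent of $a$, such that the following hold.*

(a) *If all $a_l\geq a_0$, then $H^i(Y,\mathcal E_a)=0$ for $i>0$.*

(b) *For all $a$, we have $\sum_i\ell\,H^i(Z,\mathcal E_a|_Z)\leq v\prod_l|a_l|+C(1+|a|)^{n-1}$.*

(c) *If all $a_l\geq a_0$, then $\ell\,H^0(Z,\mathcal E_a|_Z)\geq v\prod_la_l-C(1+|a|)^{n-1}$.*

*Proof.* Since $\phi$ and $\pi$ are finite, the projection formula gives
$$H^i(Y,\mathcal E_a)=H^i\big(P_R,(\pi^*\phi_*\mathcal O_Y)(a)\big),\qquad H^i(Z,\mathcal E_a|_Z)=H^i\big(P_R,(\pi^*\phi_*\mathcal O_Z)(a)\big).$$

For (a), resolve $\pi^*\phi_*\mathcal O_Y$ by finite sums of line bundles $\mathcal O(-s\mathbf 1)$. If all $a_l$ are large, the first $n+1$ terms have no higher cohomology after twisting by $a$. Cohomology on $P_R$ vanishes above degree $n$, so (a) follows.

Next, a coherent sheaf $\mathcal M$ on $P$ with support of dimension $s$ satisfies
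$$\sum_ih^i(\mathcal M(a))=O\big((1+|a|)^s\big).$$
This is clear for $s=0$. In general, restrict $\mathcal M$ to a general fibre of the $l$-th projection. By induction, changing $a_l$ by one changes the left side by $O((1+|a|)^{s-1})$, and the claim follows.

The sheaf $\pi^*\phi_*\mathcal O_Z$ is killed by a power of $\mathfrak m$. It therefore has a finite filtration in which each quotient is either a line bundle $\mathcal O_P(-s\mathbf 1)$ or a coherent sheaf on $P$ with support of dimension less than $n$. Let $v'$ be the number of quotients of the first kind. By the Künneth formula, $\mathcal O_P(a)$ has total cohomology of dimension $\prod_l|a_l+1|$ and Euler characteristic $\prod_l(a_l+1)$. This proves (b) with $v'$ in place of $v$. It also proves (c) with $v'$ in place of $v$, because $\mathcal E_a|_Z$ has no higher cohomology in that range by (a).

It remains to see that $v'=v$. The number $v'$ is the length of $\phi_*\mathcal O_Z$ at the generic point of $\mathbb P^n_k$. By Serre vanishing, for large $j$ we have
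$$\ell\big(\mathfrak a(jZ)/\mathfrak a((j+1)Z)\big)=\ell\,H^0(Z,\mathcal O_Z(-jZ))=v'j^n/n!+O(j^{n-1}).$$
Summing over $j$ gives $v'=\operatorname{vol}(Z)$. $\square$

Fix real numbers $z_1,\dots,z_n$ in the open interval $(0,r)$, and put
$$f(x)=\prod_{l=1}^n(x+z_l),\qquad a(q)=(\lfloor qz_1\rfloor,\dots,\lfloor qz_n\rfloor).$$
In all limits as $q\to\infty$, the data of Notation 4.1 are held fixed.

**Proposition 4.3.** *With $\mathcal E=\mathcal E_{a(q)}$, we have*
$$\liminf_{q\to\infty}\ \frac{\ell\big(H^0(Y,\mathcal E)/H^0(Y,\mathcal E(-qD))\big)}{v\,q^r}\ \geq\ \int_0^1f(x)\,dx-\epsilon(r+1)^r .$$

*Proof.* Write $a=a(q)$, and let $V\supseteq V_D\supseteq V_Z$ be the modules of global sections of $\mathcal E$, $\mathcal E(-qD)$ and $\mathcal E(-qZ)$. For large $q$, parts (a) and (c) of Lemma 4.2 give
$$\ell(V/V_Z)=\sum_{j=0}^{q-1}\ell\,H^0(Z,\mathcal E_{a+j\mathbf 1}|_Z)\geq v\,q^r\Big(\int_0^1f(x)\,dx+o(1)\Big).$$

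We now bound $\ell(V_D/V_Z)$. Choose once and for all a map $\pi_*\mathcal O_P\to\mathcal O(s)^{\oplus n!}$ on $\mathbb P^n_k$, with $s\geq0$, which is an isomorphism at the generic point. Since $a_l\leq rq$ for all $l$, the bundle $\mathcal O_P(rq\mathbf 1-a)$ has a nonzero section. Put $t=rq+s$. We obtain maps
$$\pi_*\mathcal O(a)\longrightarrow\pi_*\mathcal O_P\otimes\mathcal O(rq)\longrightarrow\mathcal O(t)^{\oplus n!}$$
which are isomorphisms at the generic point of $\mathbb P^n_k$.

Every component of $Z$ has dimension $n$ and is finite over $\mathbb P^n_k$. So the induced map $\mathcal E\to\mathcal O_Y(-tZ)^{\oplus n!}$ is an isomorphism at every generic point of $Z$. Because $Y$ is normal, whether a section of a vector bundle vanishes along $qZ$ can be checked at those points. We thus have an injection
$$V_D/V_Z\hookrightarrow\big(\mathfrak a(tZ+qD)\,/\,\mathfrak a((t+q)Z)\big)^{\oplus n!}.$$
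Since $Z\geq D$, we have $\mathfrak a(tZ+qD)\subseteq\mathfrak a((t+q)D)$. Theorem 3.2 now gives
$$\ell(V_D/V_Z)\leq \frac{n!}{r!}\,(t+q)^r\big(v-\operatorname{vol}(D)\big)+o(q^r)\leq\epsilon(r+1)^rv\,q^r+o(q^r).$$
Subtracting this from the estimate for $\ell(V/V_Z)$ proves the claim. $\square$

## 5. PROOF OF THE RANK BOUND

Let $U_0,\dots,U_n$ be the preimages under $\phi$ of the standard affine charts. They form an affine cover of $Y$. Fix $q$. For a quasi-coherent sheaf $\mathcal M$ on $Y$, let $C(\mathcal M)$ be the total complex of the ordered Čech complex of $\mathcal M\otimes_RA^{[q]}$. It is $\mathbb Z/2$-graded, and it is an exact functor of $\mathcal M$. Write $\delta$ for its differential and $\mathbb H^{\mathrm{ev}}(\mathcal M)$, $\mathbb H^{\mathrm{odd}}(\mathcal M)$ for its cohomology.

If $\mathcal K$ is the sheaf of rational functions, then $C(\mathcal K)$ is a dg-algebra under the cup product. It contains the complexes $C(\mathcal O_Y(jZ))$, and pole orders add under multiplication.

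**Lemma 5.1.** *The unit $1\in C(\mathcal O_Y)$ is a boundary in $C(\mathcal O_Y(rqZ))$.*

*Proof.* By Proposition 3.3 and the inequality $Z\geq D$, the class of the identity vanishes in the homology sheaf of $\mathcal O_Y(qZ)\otimes A^{[q]}$. As $U_i$ is affine, this complex has an odd section $h_i$ over $U_i$ with $\partial h_i=\mathrm{id}$.

The $h_i$ form a cochain $h$ of Čech degree zero. We have $\delta h=1-\nu$, where $\nu\in C(\mathcal O_Y(qZ))$ is a cycle of Čech degree one. The cover has $n+1$ members, so $\nu^{n+1}=0$. Hence
$$\delta\big(h(1+\nu+\dots+\nu^n)\big)=1-\nu^{n+1}=1 .$$
The element in parentheses has poles bounded by $(n+1)qZ=rqZ$. $\square$

**Proposition 5.2.** *Under Hypothesis 3.1, for all $z_1,\dots,z_n\in(0,r)$ the polynomial $f(x)=\prod_l(x+z_l)$ satisfies*
$$\int_0^1f(x)\,dx\ \leq\ \frac{b^2}{2}\int_{-r}^0|f(x)|\,dx .$$

*Proof.* Let $a=a(q)$ and $\mathcal E=\mathcal E_a$, and consider the $R$-linear map
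$$\theta\colon H^0(Y,\mathcal E)\longrightarrow\mathbb H^{\mathrm{ev}}(\mathcal E),\qquad s\longmapsto[s\otimes\mathrm{id}].$$
We estimate the length of its image from both sides.

**Step 1.** Suppose $\theta(s)=0$. Taking components of Čech degree zero shows that $s\otimes\mathrm{id}$ is a boundary over each $U_i$. Since $\mathcal E$ is locally free, Proposition 3.3 shows that $s$ is a section of $\mathcal E(-qD)$. Proposition 4.3 therefore gives
$$\ell(\operatorname{im}\theta)\geq v\,q^r\Big(\int_0^1f(x)\,dx-\epsilon(r+1)^r+o(1)\Big).$$

**Step 2.** Multiplication by a section $s$ is a chain map $C(\mathcal O_Y(rqZ))\to C(\mathcal E(rqZ))$. By Lemma 5.1, the image of $\theta$ maps to zero in $\mathbb H^{\mathrm{ev}}(\mathcal E(rqZ))$. It therefore lies in the image of the connecting map from $\mathbb H^{\mathrm{odd}}(\mathcal E(rqZ)/\mathcal E)$. The sheaf $\mathcal E(rqZ)/\mathcal E$ has a filtration with quotients $\mathcal E_{a-j\mathbf 1}|_Z$ for $1\leq j\leq rq$. So
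$$\ell(\operatorname{im}\theta)\leq\sum_{j=1}^{rq}\ell\,\mathbb H^{\mathrm{odd}}(\mathcal E_{a-j\mathbf 1}|_Z).$$

**Step 3.** Regard $A^{[q]}$ as a $2$-periodic $\mathbb Z$-graded complex, each term of which is free of rank $b^2/2$. Let $\mathcal M$ be a coherent sheaf on $Z$. The Čech double complex is bounded in the Čech direction, so the spectral sequence with first page $H^*(Z,\mathcal M)\otimes_RA^{[q]}$ converges to $\mathbb H(\mathcal M)$. Thus
$$\ell\,\mathbb H^{\mathrm{odd}}(\mathcal M)\leq\frac{b^2}2\sum_i\ell\,H^i(Z,\mathcal M).$$
Combining this with Step 2 and Lemma 4.2(b), we find
$$\ell(\operatorname{im}\theta)\leq\frac{b^2}2\sum_{j=1}^{rq}\Big(v\prod_l|a_l-j|+O(q^{n-1})\Big)=\frac{b^2}{2}\,v\,q^r\Big(\int_{-r}^0|f(x)|\,dx+o(1)\Big).$$

Compare this with Step 1, divide by $vq^r$, and let $q\to\infty$. The resulting inequality involves only $b$, $r$, $f$ and $\epsilon$. Now let $\epsilon\to0$. $\square$

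We return to arbitrary rings.

**Theorem 5.3.** *Let $R$ be a local ring which contains a field and has dimension at least $r\geq1$. Every isolated factorization $F$ over $R$ satisfies*
$$\operatorname{rank}F\ \geq\ B(r)\ \geq\ \frac{e^{\sqrt r}}{2\sqrt r}.$$
*If $R$ does not contain a field, the same holds when $\dim R\geq r+1$.*

*Proof.* If $R$ does not contain a field, its residue field has characteristic $p>0$. We then pass to $R/pR$, which contains $\mathbb F_p$ and has dimension at least $\dim R-1$. So assume that $R$ contains a field, and put $b=\operatorname{rank}F$.

If $r=1$, then $d\neq0$ because the support is not all of $\operatorname{Spec}R$. Hence $b\geq2>\sqrt2=B(1)$.

Let $r\geq2$. By Proposition 2.4 we may assume Hypothesis 3.1. Take $z_l=r\sin^2(l\pi/2r)$ for $1\leq l\leq n$. Then $f(x)$ is a positive multiple of $U_n(1+2x/r)$, where $U_n(\cos\vartheta)=\sin(r\vartheta)/\sin\vartheta$ is the Chebyshev polynomial of the second kind. Put $\alpha=\operatorname{arsinh}(r^{-1/2})$, so that $1+2/r=\cosh2\alpha$. The substitutions $1+2x/r=\cos\vartheta$ and $1+2x/r=\cosh\vartheta$ give
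$$\int_{-r}^0|U_n(1+2x/r)|\,dx=\frac r2\int_0^\pi|\sin r\vartheta|\,d\vartheta=r,$$
$$\int_0^1U_n(1+2x/r)\,dx=\frac r2\int_0^{2\alpha}\sinh r\vartheta\,d\vartheta=\sinh^2(r\alpha).$$
Proposition 5.2 now reads $\sinh^2(r\alpha)\leq rb^2/2$, which says that $b\geq B(r)$.

For the second inequality, note that $B(1)=\sqrt2>e/2$. For $r\geq2$, the bound $\operatorname{arsinh}x\geq x-x^3/6$ gives $r\alpha\geq\sqrt r-0.12\geq1.29$. Hence $\sinh(r\alpha)\geq0.46\,e^{r\alpha}\geq0.4\,e^{\sqrt r}$, and $0.4\sqrt2>1/2$. $\square$

**Remark 5.4.** The proof uses positive characteristic only to replace $D$ by a large multiple, on a fixed model and without changing the rank. This is why the bound does not depend on $p$.

The following form of the theorem is the one used in Part 2.

**Corollary 5.5.** *Let $S=k[x_1,\dots,x_t]$ for a field $k$, and let $F$ be a periodic complex over $S$ whose support has dimension at most $t-r$, where $r\geq1$. If the fibre $F\otimes_Sk$ at the origin is not acyclic, then $\dim_kH(F\otimes_Sk)\geq B(r)$.*

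*Proof.* Let $F'$ be the minimal part of the localization of $F$ at the origin. By Lemma 2.2 it is nonzero of rank $\dim_kH(F\otimes_Sk)$. Let $\mathfrak p$ be a minimal element of its support; then $\mathfrak p$ has height at least $r$. The minimal part of $F'_{\mathfrak p}$ is isolated, and its rank is at most that of $F'$. Apply Theorem 5.3. $\square$

**Corollary 5.6.** *Let $(R,\mathfrak m)$ be a local ring of dimension $r\geq1$ which contains a field.*

(a) *A bounded complex of finite free $R$-modules with nonzero homology of finite length has total rank at least $B(r)$.*

(b) *Suppose that $R$ is regular, that $0\neq w\in\mathfrak m^2$, and that $R/(w)$ has an isolated singularity. If $w\cdot\mathrm{id}$ is a product of two $s\times s$ matrices with entries in $\mathfrak m$, where $s\geq1$, then $2s\geq B(r)$.*

*Proof.* In (a) the complex is contractible at every prime $\mathfrak p\neq\mathfrak m$, but not at $\mathfrak m$. Reduce its grading modulo two and pass to the minimal part.

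In (b) the two matrices define a minimal factorization of rank $2s$. At $\mathfrak p\neq\mathfrak m$, either $w$ is a unit or $R_{\mathfrak p}/(w)$ is regular. In both cases the factorization is a sum of copies of $(1,w)$ and $(w,1)$, by [16]. So it is isolated. $\square$

# Part 2. Free $G$-spectra

We call a $G$-spectrum *finite with isotropy in $\mathcal F$* if it lies in the thick subcategory generated by the $G/H_+$ with $H\in\mathcal F$. It is *finite free* if we can take $\mathcal F=\{1\}$. When the coefficients are rational, the same terms apply to rational $G$-spectra.

## 6. THE RATIONAL CASE

Let $T$ be a torus of rank $t$, and let $S=H^*(BT;\mathbb Q)$, a polynomial ring on $t$ classes of degree two. For a $T$-spectrum $X$, write $M(X)$ for the rational cochains of its Borel construction. We regard this as a dg-module over $S$, using a quasi-isomorphism $S\to C^*(BT;\mathbb Q)$. It is the module which corresponds to the cofree spectrum $F(ET_+\wedge X,S^0)$ in the algebraic model [31, 8.4].

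We need only two standard facts about the exact functor $M$; see [2, 20].

- The homology of $M(T/K_+)$ is $H^*(BK;\mathbb Q)$, a quotient of $S$ of Krull dimension $\dim K$.
- The natural map $\mathbb Q\otimes^{\mathbb L}_SM(X)\to C^*(X;\mathbb Q)$ is a quasi-isomorphism for $X=T/K_+$, by the Eilenberg–Moore theorem. It is therefore one for every finite $X$.

**Proposition 6.1.** *Let $r\geq1$, and let $X$ be a finite $T$-spectrum with isotropy in the subgroups of dimension at most $t-r$. If $H_*(X;\mathbb Q)\neq0$, then $\dim H_*(X;\mathbb Q)\geq B(r)$.*

*Proof.* The $X$ for which $H^*M(X)$ is finitely generated of Krull dimension at most $t-r$ form a thick subcategory. By the first fact it contains our $X$.

Since $S$ has finite global dimension, $M(X)$ is quasi-isomorphic to a dg-module $F$ built from finitely many shifts of $S$. As $S$ lies in even degrees, reducing the grading modulo two makes $F$ a periodic complex.

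The complex $\operatorname{End}(F)$ is built from finitely many shifts of $F$. Hence the support of $F$ lies in that of $H^*M(X)$, and has dimension at most $t-r$. By the second fact, $H(F\otimes_S\mathbb Q)\cong H^*(X;\mathbb Q)$. Apply Corollary 5.5. $\square$

## 7. THE MODULAR CASE

Let $k$ be a field of characteristic $p$, and let $E$ be an elementary abelian $p$-group with basis $g_1,\dots,g_t$. The cohomology of $E$ is not polynomial when $p$ is odd, so we use a different periodic complex. Put $S=k[x_1,\dots,x_t]$ and
$$\tau=\sum_ix_i(g_i-1)\in S\otimes_kkE .$$
Note that $\tau^p=0$.

**Definition 7.1.** Let $(C,d_C)$ be a bounded complex of finite dimensional $kE$-modules. Define
$$\Theta(C)=(S\otimes_kC)\,e_0\oplus(S\otimes_kC)\,e_1,$$
where $ce_i$ has parity $|c|+i$, with differential
$$d(ce_1)=(d_Cc)\,e_1+(-1)^{|c|}\tau c\,e_0,\qquad d(ce_0)=(d_Cc)\,e_0+(-1)^{|c|}\tau^{p-1}c\,e_1 .$$

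This is a periodic complex over $S$. Its fibre at the origin is the sum of two shifts of $C$.

The assignment $g\mapsto g-1$ identifies $k\otimes E$ with $\operatorname{rad}(kE)/\operatorname{rad}^2(kE)$, and $\operatorname{Spec}S$ is the affine space on this vector space. For a subgroup $K\leq E$, write $L_K\subseteq\operatorname{Spec}S$ for the linear subspace spanned by $K$. Its dimension is the rank of $K$.

**Lemma 7.2.** *Let $\mathcal F$ be a set of subgroups of $E$. If $C$ lies in the thick subcategory of $D^b(kE)$ generated by the modules $k[E/K]$ with $K\in\mathcal F$, then the support of $\Theta(C)$ lies in $\bigcup_{K\in\mathcal F}L_K$.*

*Proof.* Fix a prime $\mathfrak p$ outside this union. The functor $C\mapsto\Theta(C)\otimes k(\mathfrak p)$ is exact and commutes with mapping cones. A bounded acyclic complex is a finite iterated extension of cones of identity maps, so the functor preserves acyclicity. Its homology therefore defines a homological functor on $D^b(kE)$. By Lemma 2.2 it suffices to show that this functor vanishes on $k[E/K]$ for each $K\in\mathcal F$.

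Since $\mathfrak p\notin L_K$, the image of $\tau$ in $\Lambda=k(\mathfrak p)[E/K]$ is not in the square of the radical. Extend it to a minimal generating set of the radical. All these generators have zero $p$-th power, so by counting dimensions $\Lambda$ is the truncated polynomial algebra on them. In particular $\Lambda$ is free over $k(\mathfrak p)[\tau]/(\tau^p)$. The periodic complex on $\Lambda$ with differentials $\tau$ and $\tau^{p-1}$ is therefore exact. $\square$

**Proposition 7.3.** *Let $r\geq1$, and let $X$ be a finite $E$-spectrum with isotropy in the subgroups of rank at most $t-r$. If $H_*(X;k)\neq0$, then $\dim_kH_*(X;k)\geq B(r)/2$.*

*Proof.* Taking chains gives an exact functor from $E$-spectra to the derived category of $kE$, and it sends $E/K_+$ to $k[E/K]$. The chains on $X$ are thus represented by a complex $C$ to which Lemma 7.2 applies. So the support of $\Theta(C)$ has dimension at most $t-r$. The homology of its fibre at the origin has dimension $2\dim_kH_*(X;k)$. Apply Corollary 5.5. $\square$

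## 8. COMPACT LIE GROUPS AND PRODUCTS OF SPHERES

**Theorem 8.1.** *Let $G$ be a compact Lie group, $k$ a field, and $r\geq1$. Let $X$ be a finite $G$-spectrum with isotropy in the subgroups $H$ for which $\operatorname{rk}_kH\leq\operatorname{rk}_kG-r$. If $H_*(X;k)\neq0$, then*
$$\dim_kH_*(X;k)\ \geq\ \frac{B(r)}2\ \geq\ \frac{e^{\sqrt r}}{4\sqrt r}.$$
*In characteristic zero the bound improves to $B(r)$. In particular, the theorem applies to finite free $G$-spectra with $r=\operatorname{rk}_kG$.*

*Proof.* Let $L$ be a maximal torus of $G$ if $k$ has characteristic zero, and an elementary abelian $p$-subgroup of maximal rank if $k$ has characteristic $p$. By Illman's theorem [26], each $G/H$ is a finite $L$-CW complex. Its isotropy groups have the form $L\cap gHg^{-1}$, so they have $\operatorname{rk}_k$ at most $\operatorname{rk}_kH$. The restriction of $X$ to $L$ therefore satisfies the hypothesis of Proposition 6.1 or of Proposition 7.3. $\square$

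**Remark 8.2.** For a nonempty finite $G$-CW complex $X$ we can apply the theorem to $\Sigma^\infty X_+$. This covers free actions of $(\mathbb Z/p)^r$ with coefficients in $\mathbb F_p$, and almost free torus actions with coefficients in $\mathbb Q$.

Now let $G$ be connected of rank $r\geq 8$. The compact objects of rational cofree $G$-spectra are the finite free ones, so each nonzero compact object has total Betti number at least $B(r)$. For a torus, the examples of [28] show that $B(r)$ cannot be replaced by $2^r$. We do not know whether the true minimum grows exponentially.

Recall that the rank of a finite group is the maximum of its $p$-ranks.

**Theorem 8.3.** *Let $G$ be a finite group, and let $X$ be a finite free $G$-CW complex homotopy equivalent to a product of $m\geq1$ spheres. Then the rank $r$ of $G$ satisfies*
$$\sqrt r-\log\sqrt r\leq(m+2)\log2$$
*whenever $r\geq1$. In particular $r<(m+3)^2$, and $r\leq\big((\log2)^2+o(1)\big)m^2$ as $m\to\infty$.*

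*Proof.* Choose a prime $p$ for which the $p$-rank of $G$ is $r$. Since $\dim H_*(X;\mathbb F_p)=2^m$, Theorem 8.1 gives $2^m\geq e^{\sqrt r}/(4\sqrt r)$. Taking logarithms gives the displayed inequality, and the asymptotic statement follows from it.

The function $\psi(x)=x-\log x$ is increasing for $x\geq1$. We have $\psi(4)>3\log2$, and $\psi'(x)\geq3/4>\log2$ for $x\geq4$. Hence $\psi(m+3)>(m+2)\log2$ for all $m\geq1$, and so $\sqrt r<m+3$. $\square$

## REFERENCES

[1] A. Adem and W. Browder, The free rank of symmetry of $(S^n)^k$, *Invent. Math.* 92 (1988).

[2] C. Allday and V. Puppe, *Cohomological methods in transformation groups*, Cambridge University Press, 1993.

[3] M. Amann, Cohomological consequences of (almost) free torus actions, arXiv:1204.6276.

[4] M. Amann and L. Zoller, The toral rank conjecture and variants of equivariant formality, arXiv:1910.04746.

[5] L. L. Avramov, R.-O. Buchweitz and S. Iyengar, Class and rank of differential modules, *Invent. Math.* 169 (2007).

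[6] D. J. Benson and J. F. Carlson, Complexity and multiple complexes, *Math. Z.* 195 (1987).

[7] S. Boucksom, T. de Fernex and C. Favre, The volume of an isolated singularity, *Duke Math. J.* 161 (2012).

[8] W. Browder, Cohomology and group actions, *Invent. Math.* 71 (1983).

[9] W. Bruns and J. Herzog, *Cohen–Macaulay rings*, revised edition, Cambridge University Press, 1998.

[10] R.-O. Buchweitz, G.-M. Greuel and F.-O. Schreyer, Cohen–Macaulay modules on hypersurface singularities II, *Invent. Math.* 88 (1987).

[11] J. F. Carlson, The varieties and the cohomology ring of a module, *J. Algebra* 85 (1983).

[12] G. Carlsson, On the rank of abelian groups acting freely on $(S^n)^k$, *Invent. Math.* 69 (1982).

[13] G. Carlsson, Free $(\mathbb Z/2)^k$-actions and a problem in commutative algebra, in *Transformation groups, Poznań 1985*, Lecture Notes in Math. 1217, 1986.

[14] S. D. Cutkosky, Asymptotic multiplicities of graded families of ideals and linear series, *Adv. Math.* 264 (2014).

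[15] W. G. Dwyer and J. P. C. Greenlees, Complete modules and torsion modules, *Amer. J. Math.* 124 (2002).

[16] D. Eisenbud, Homological algebra on a complete intersection, with an application to group representations, *Trans. Amer. Math. Soc.* 260 (1980).

[17] D. Eisenbud and D. Erman, Categorified duality in Boij–Söderberg theory and invariants of free complexes, *J. Eur. Math. Soc.* 19 (2017).

[18] D. Eisenbud and F.-O. Schreyer, Betti numbers of graded modules and cohomology of vector bundles, *J. Amer. Math. Soc.* 22 (2009).

[19] D. Erman, Matrix factorizations of generic polynomials, arXiv:2112.08864.

[20] Y. Félix, S. Halperin and J.-C. Thomas, *Rational homotopy theory*, Springer, 2001.

[21] J. P. C. Greenlees and B. Shipley, An algebraic model for free rational $G$-spectra for connected compact Lie groups $G$, *Math. Z.* 269 (2011).

[22] S. Halperin, Rational homotopy and torus actions, in *Aspects of topology*, London Math. Soc. Lecture Note Ser. 93, 1985.

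[23] B. Hanke, The stable free rank of symmetry of products of spheres, *Invent. Math.* 178 (2009).

[24] A. Heller, A note on spaces with operators, *Illinois J. Math.* 3 (1959).

[25] Y. Hu and J. Li, Derived resolution property for stacks, Euler classes and applications, *Math. Res. Lett.* 18 (2011).

[26] S. Illman, The equivariant triangulation theorem for actions of compact Lie groups, *Math. Ann.* 262 (1983).

[27] S. B. Iyengar, L. Ma and M. E. Walker, Lim Ulrich sequences and Boij–Söderberg cones of sheaves on projective varieties, *Forum Math. Sigma* 11 (2023).

[28] S. B. Iyengar and M. E. Walker, Examples of finite free complexes of small rank and small homology, *Acta Math.* 221 (2018).

[29] J. Lipman and B. Teissier, Pseudo-rational local rings and a theorem of Briançon–Skoda about integral closures of ideals, *Michigan Math. J.* 28 (1981).

[30] L. Ma, Lim Ulrich sequences and Lech's conjecture, *Invent. Math.* 231 (2023).

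[31] L. Pol and J. Williamson, The Left Localization Principle, completions, and cofree $G$-spectra, *J. Pure Appl. Algebra* 224 (2020), with corrigendum.

[32] K. VandeBogert, Carlsson's conjecture and the generalized total rank conjecture in characteristic two, arXiv:2607.22844.

[33] M. E. Walker, Total Betti numbers of modules of finite projective dimension, *Ann. of Math.* 186 (2017).

[34] L. Zoller, New bounds on the toral rank with application to cohomologically symplectic spaces, *Transform. Groups* 25 (2020).
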